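\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\fa{\mathfrak{a}}
\def\eps{\varepsilon}
\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\sd{\mathsf{d}}
\def\sr{\mathsf{r}}
\def\one{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Wu's correction for hard spheres and general\\ repulsive potentials: an upper bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a three-dimensional Bose gas at density $\rho$ in the thermodynamic limit. The particles are hard spheres or, more generally, interact through an even potential with values in $[0,\infty]$, decaying like $|x|^{-4-\delta}$ and having scattering length $\fa$. We prove an upper bound for the ground state energy density that contains the Lee-Huang-Yang term and the logarithmic third order term predicted by Wu, Hugenholtz-Pines and Sawada. The remainder has relative size $\rho\fa^3$, the order of the first non-universal correction.
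\end{abstract}

\section{Introduction}

The ground state energy of a dilute Bose gas is expected to depend on the interaction only through the scattering length $\fa$, up to a remarkably high order. At density $\rho$, the predicted energy per unit volume is
\begin{equation}\label{eq:Wu}
e(\rho)=4\pi\fa\rho^2\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)+O(\rho\fa^3)\Big].
\end{equation}
The second term is due to Lee-Huang-Yang \cite{LHY}. The third was found by Wu \cite{Wu}, in a computation for hard spheres, and by Hugenholtz-Pines \cite{HP} and Sawada \cite{Sa}. At the next order, further details of the interaction are expected to enter \cite{BN}.

The first term in \eqref{eq:Wu} was justified by Dyson \cite{Dy} and Lieb-Yngvason \cite{LY}. Lower bounds containing the second term are due to Fournais-Solovej \cite{FS1,FS2}. The corresponding upper bound was obtained for integrable potentials in \cite{YY,BCS}. For hard spheres, after the bound of the correct order in \cite{BCGOPS}, it was proven by Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS}, who then extended it to all even, repulsive, compactly supported potentials \cite{BBCOS2}. In these two works the relative error is $(\rho\fa^3)^{1/2+\delta}$, for a small $\delta>0$.

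Less is known about the third term. It was derived in the Gross-Pitaevskii regime in \cite{COSS}. In the thermodynamic limit, Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS} proved the upper bound in \eqref{eq:Wu} for radial, compactly supported $V\in L^2(\bR^3)$, possibly with a negative part. This excludes hard cores. Here we prove the upper bound in \eqref{eq:Wu} for hard spheres and, with the same argument, for a general class of repulsive interactions.

Let $V:\bR^3\to[0,\infty]$ be measurable and even. We assume that, for some $R_0>0$ and $0<\delta<1$,
\begin{equation}\label{eq:V}
V(x)\le R_0^{-2}\,(R_0/|x|)^{4+\delta}\qquad\text{for } |x|\ge R_0 .
\end{equation}
The scattering length is defined by
\begin{equation}\label{eq:a}
4\pi\fa=\inf\Big\{\int |\nabla h|^2+\tfrac12Vh^2 \;:\; 1-h\in\dot H^1(\bR^3)\Big\}.
\end{equation}
Hard spheres correspond to $V=\infty$ for $|x|\le\fa$ and $V=0$ otherwise. We denote by $E(N,L)$ the infimum of the quadratic form of
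\[ H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N V(x_i-x_j) \]
over normalized symmetric wave functions on a cube of side $L$, with Dirichlet boundary conditions. The energy density $e(\rho)$ is the limit of $E(N,L)/L^3$ as $N,L\to\infty$ with $N/L^3=\rho$; see \cite[Section 3.5]{R}.

\begin{theorem}\label{thm:main}
Let $V$ be as above, with $\fa>0$. There is a constant $C>0$, depending only on $R_0/\fa$ and $\delta$, such that
\[
e(\rho)\le4\pi\fa\rho^2\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)+C\rho\fa^3\Big]
\]
whenever $\rho\fa^3\le 1/C$.
\end{theorem}

\textbf{Remark.} For compactly supported $V$, a Dirichlet state is also a trial state on a slightly larger torus. The theorem therefore applies to the periodic definition of $e(\rho)$ used in \cite{BBCOS,BBCOS2}. The decay in \eqref{eq:V} is essentially the one assumed in \cite{FS2,RT}.

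\textbf{Remark.} According to \eqref{eq:Wu}, only the value of $C$ in Theorem \ref{thm:main} can be improved. We do not prove the matching lower bound, which to our knowledge is open for every potential.

\medskip

Our trial state is a positive function of Jastrow-Feenberg type \cite{F}, $\psi=e^{\Phi}\prod_{i<j}f(x_i-x_j)$. Its energy is, formally, the expectation in the probability measure proportional to $\psi^2$ of
\begin{equation}\label{eq:local}
\sum_{i\ne j}\Big(\frac V2-\frac{\Delta f}{f}\Big)(x_i-x_j)-\sum_{i,j,l}\frac{\nabla f}{f}(x_i-x_j)\cdot\frac{\nabla f}{f}(x_i-x_l)+\sum_i|\nabla_i\Phi|^2 ,
\end{equation}
where $i,j,l$ are distinct. If the sum over $i$ in the second term is replaced by $\rho\int dx_i$, the first two terms cancel up to a constant, provided $f\simeq1-\omega$ with $k^2(\wh\omega+\rho\wh\omega^2)\simeq4\pi\fa$. This is the pair function of Bogoliubov theory, with the $|x|^{-2}$ tail described in \cite{RC}; a similar equation appears in Lieb's simplified approach \cite{L}. Because of the cancellation, a bound on the size of the non-explicit part of the pair correlations is enough. The factor $f$ produces the Lee-Huang-Yang term and a logarithmic term with coefficient $6\pi$. The rest of Wu's coefficient comes from a three-body sum $\Phi\simeq\sum w(x_i,x_j,x_l)$, where $w$ solves a Poisson equation whose source is the second term of \eqref{eq:local}.

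The main task is to control the measure $\psi^2$. It is a Gibbs measure with a long-range interaction, outside the regime in which the cluster expansion of \cite{BCGOPS} converges. As in \cite{BBCOS}, we work in Fock space and use an exact formula for $a_x\Psi$, so that the normalization never has to be computed. For a positive state this formula is the Georgii-Nguyen-Zessin identity \cite{G,NZ}. We combine it with a Poincar\'e inequality, obtained from the Bochner identity for birth and death processes \cite{KL,BCDP}. It was observed in \cite{KKO} that a positive definite interaction has a favorable sign in this identity, however large its integral is. We introduce two cutoffs, which make this observation applicable in the presence of a hard core and of a three-body term, and which are almost never active. One of them restricts the local number of particles; a cutoff of this kind was used for the cubic transformation in \cite{BOSS}.

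Section \ref{sec:trial} contains the construction of the trial state and two propositions on its particle number and its energy. Theorem \ref{thm:main} is deduced from them in Section \ref{sec:proof}. The Poincar\'e inequality and the resulting bounds on correlations are proven in Section \ref{sec:apri}, and the energy is computed in Section \ref{sec:energy}. Estimates on the kernels are deferred to Appendix \ref{app}.

\section{The Trial State}\label{sec:trial}

We choose units with $\fa=1$, assume $\rho$ small, and set
\[ \eps=\rho^{1/2},\qquad \xi=\eps^{-1},\qquad \jp x=1+|x|,\qquad \Omega(x)=\jp x^{-1}(1+\eps|x|)^{-1}. \]
We let $\ell$ be a power of $2$ with $c\xi/2<\ell\le c\xi$, where the small constant $c>0$ is fixed after Lemma \ref{lm:det}. All constants may depend on $R_0$ and $\delta$. Up to and including Lemma \ref{lm:det}, those denoted by $C$ do not depend on $c$. We fix a smooth radial $0\le\varphi\le1$ with $\varphi(x)=1$ for $|x|\le1$ and $\varphi(x)=0$ for $|x|\ge2$, and we put $\chi_r(x)=1-\varphi(x/r)$.

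We begin with the two-body correlations. Let
\begin{equation}\label{eq:omega}
b=1+\frac{16}{3\sqrt\pi}\,\eps,\qquad M^2=16\pi b\rho,\qquad \wh\omega(k)=\frac1{2\rho}\Big(\sqrt{1+\frac{M^2}{k^2+\rho^2}}-1\Big),
\end{equation}
where $\wh h(k)=\int h(x)e^{-ik\cdot x}dx$. The term $\rho^2$ is an infrared cutoff. Let $\varpi$ be the image, under $t\mapsto(t^2+\rho^2)^{1/2}$, of the probability measure $\frac{4}{\pi M^2}\sqrt{M^2-t^2}\,dt$ on $[0,M]$. An elementary integration gives $\wh\omega(k)=4\pi b\int(k^2+s^2)^{-1}d\varpi(s)$. Hence $\Delta\omega=q-4\pi b\,\delta_0$, with
\begin{equation}\label{eq:yukawa}
\omega(x)=\frac b{|x|}\int e^{-s|x|}d\varpi(s),\qquad q(x)=\frac b{|x|}\int s^2e^{-s|x|}d\varpi(s).
\end{equation}
Since $(k^2+\rho^2)(\wh\omega+\rho\wh\omega^2)=4\pi b$, we have
\begin{equation}\label{eq:riccati}
\wh q=4\pi b-k^2\wh\omega=\rho k^2\wh\omega^2+\wh Y,\qquad Y(x)=b\rho^2\frac{e^{-\rho|x|}}{|x|}.
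\end{equation}

Let $f_0$ be the minimizer of \eqref{eq:a}, and let $R_1\ge2R_0+1$ be a constant such that $f_0\ge1/2$ for $|x|\ge R_1$. We join $f_0$ to $1-\omega$ by setting
\begin{equation}\label{eq:f}
f=bf_0+\chi_{R_1}u-b\chi_\xi f_1,\qquad u=1-\omega-b\Big(1-\frac1{|x|}\Big),\qquad f_1=f_0-1+\frac1{|x|}.
\end{equation}
Thus $f=bf_0$ for $|x|\le R_1$, and $f=1-\omega+b(1-\chi_\xi)f_1$ for $|x|\ge2R_1$. We also define
\[ m=1-f^2,\qquad \beta=2\omega-m,\qquad A=\frac{\nabla f}{f},\qquad B=f\nabla f,\qquad \wh g=\frac{2\wh\omega}{1+2\rho\wh\omega}, \]
with $A=0$ where $f=0$.

\begin{lemma}\label{lm:two}
\begin{enumerate}
\item[(i)] For $j\le2$, $|\nabla^j\omega|\lesssim|x|^{-1-j}(1+\eps|x|)^{-1}$. Moreover $0\le q\lesssim\rho|x|^{-1}(1+\eps|x|)^{-3}$, $\int q=4\pi b$, and
\[ \big||x|\omega-1\big|+\big||x|^2\nabla\omega+x/|x|\big|+\big||x|q/\rho-4\pi\big|\lesssim\eps\jp x . \]
\item[(ii)] We have $0\le f\le1$, $m\lesssim\Omega$ and $\|B\|_2\lesssim1$. For $|x|\ge2R_1$,
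\[ |f-1+\omega|+|\beta-\omega^2|\lesssim|x|^{-2-\delta}\one_{|x|\le2\xi},\qquad |A+\nabla\omega|+|B+\nabla\omega|\lesssim|x|^{-1}\Omega^2 . \]
Consequently $\|\omega\|_2^2+\|\Omega\|_2^2+\|\beta\|_1+\|B\|_{4/3}^4\lesssim\xi$, $\|\beta\|_2+\|\nabla\beta\|_{4/3}\lesssim1$ and $\|\nabla\beta\|_1\lesssim\log\xi$.
\item[(iii)] There is a function $Q$, vanishing for $|x|<R_1$, such that
\begin{equation}\label{eq:weak}
\int\nabla f\cdot\nabla(f\phi)+\tfrac12Vf^2\phi=\int Qf\phi
\end{equation}
for all compactly supported $\phi\in H^1\cap L^\infty$. We have $Q=q+Q_1+Q_2$, where $\|Q_1\|_1\lesssim\rho$, $\|Q_2\|_1\lesssim\eps$, $\int Q_2=0$, and $Q_2=0$ for $|x|<\xi$.
\item[(iv)] We have $0\le g\le2\omega$, $\rho\|g\|_1\le1$ and $g+2\rho\,\omega*g=2\omega$.
\end{enumerate}
\end{lemma}

Next we define the three-body correlations. Let $A_0(x)=x/|x|^3$, and let $v(x_1,x_2,x_3)$ be the sum of $A_0(x_i-x_j)\cdot A_0(x_i-x_l)$ over all permutations $(i,j,l)$ of $(1,2,3)$. Translation invariant three-body kernels have Fourier transforms on the plane $k_1+k_2+k_3=0$, which we equip with the measure $d\mathbf k=(2\pi)^{-6}dk_1dk_2$. If the triangle with sides $|k_j|$ has angles $\alpha_j$ and circumradius $t$, then $|k_j|=2t\sin\alpha_j$ and $\sum_j\sin2\alpha_j=4\prod_j\sin\alpha_j$. Therefore
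\begin{equation}\label{eq:v}
\wh v=32\pi^2\,\frac{\sum_j|k_j|\cos\alpha_j}{|k_1||k_2||k_3|}=\frac{16\pi^2}{t^2}=64\pi^2\,\frac{|k_1\times k_3|^2}{k_1^2k_2^2k_3^2}.
\end{equation}
With $\Pi^r=\prod_j\varphi(rk_j)$, $\Pi_R=\prod_j\chi_{1/R}(k_j)$ and $\mathbf k^2=k_1^2+k_2^2+k_3^2$, we set
\[ \wh w=\Pi^1\,\Pi_\ell\,\frac{\wh v}{\mathbf k^2},\qquad \wh w_R=\Pi^1(\Pi_R-\Pi_{R/2})\frac{\wh v}{\mathbf k^2},\qquad R=1,2,4,\dots,\ell . \]
Then $w=\sum_Rw_R$. Each $w_R$ is real and symmetric, and its integral over any one variable vanishes. For a triple of points, we write $\sd$ for the largest and $\sr$ for the smallest mutual distance.

\begin{lemma}\label{lm:three}
For every $n$,
\[ |\nabla w_R|\le C_nR^{-3}\Big(1+\log_+\frac R{\jp\sr}\Big)\Big(1+\frac\sd R\Big)^{-n},\qquad |w|+|\nabla w|\le C_n\jp\sd^{-2}\Big(1+\frac\sd\ell\Big)^{-n}. \]
\end{lemma}

To introduce the cutoffs, we separate the long-range part of $f$. In terms of the heat kernel $p_\tau$, we have $\omega=\int_0^\infty\theta(\tau)p_\tau\,d\tau$, with
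\begin{equation}\label{eq:theta}
\theta(\tau)=4\pi b\int e^{-\tau s^2}d\varpi(s)\le Ce^{-\rho^2\tau}(1+\rho\tau)^{-1/2}.
\end{equation}
We define $\omega_+=\int_{\ell^2}^{\rho^{-3}}\theta(\tau)p_\tau\,d\tau$ and $f_-=fe^{\omega_+}$. Notice that $0\le\omega_+\le\min(\omega,C/\ell)$.

\begin{lemma}\label{lm:short}
We have $0\le f_-\le1$ and $\|1-f_-^2\|_1\le C(\ell^2+\xi)$.
\end{lemma}

We now pass to the torus $\Lambda$ of side $L$, where $L\to\infty$ at fixed $\rho$. Without changing the notation, we periodize $f$ and $f_-$ multiplicatively, and $V$ and the other kernels additively. The functions $m,\beta,A,B$ keep their definitions in terms of $f$ and $\omega$. Since $1-f,\omega,g,w$ decay faster than any power and $V,Q$ are integrable at infinity, the upper bounds above remain valid for large $L$, up to exponentially small terms, with $|x|$ the distance on $\Lambda$. Integrals over $\Lambda$ differ from those over $\bR^3$ by $o(1)$, and \eqref{eq:weak} holds with an error $o(1)$ in $fQ$ in $L^1(\Lambda)$. These errors disappear in the limit and will not be displayed.

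Let $X=\{x_1,\dots,x_N\}$ be a finite configuration in $\Lambda$, and write $n(h)=\sum_jh(x_j)$. Let $\Theta$ be a smooth even function with $\Theta(t)=t^2$ for $|t|\le1$, $0\le\Theta''\le2$, and $\Theta''(t)=0$ for $|t|\ge2$. We set
\[ \sigma_\tau(y)=n\big(p_{\tau/2}(y-\cdot)\big)-\rho,\qquad T_\tau=\rho(1+\rho\tau)^{-5/8},\qquad\Theta_\tau(t)=T_\tau^2\,\Theta(t/T_\tau), \]
and
\[ U=\int_{\ell^2}^{\rho^{-3}}d\tau\,\theta(\tau)\int dy\,\sigma_\tau(y)^2,\qquad \wt U=\int_{\ell^2}^{\rho^{-3}}d\tau\,\theta(\tau)\int dy\,\Theta_\tau(\sigma_\tau(y)). \]
Expanding the square, $U$ equals $2\sum_{i<j}\omega_+(x_i-x_j)$ plus an affine function of $N$.

For the second cutoff, let $\vartheta(x)$ be the periodization of $(2+x^2)^{-1/2}(1+x^2/\ell^2)^{-2}$, and let $\nu(y)=n(\vartheta(y-\cdot))$. Let $0\le\Xi\le1$ be smooth, equal to $1$ on $[0,30]$ and to $0$ on $[31,\infty)$. We define $W=\sum_{i<j<l}w(x_i,x_j,x_l)$ and
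\[ \wt W=\sum_iG(x_i,X\setminus x_i),\qquad G(y,X)=\frac13\,\Xi(\nu(y))\sum_{j<l}w(y,x_j,x_l). \]
For an activity $z>0$, let
\begin{equation}\label{eq:psi}
\psi(X)=z^{N/2}\,e^{\wt W-\wt U/2}\prod_{i<j}f_-(x_i-x_j)=e^{c_1N+c_2}\,e^{\Phi}\prod_{i<j}f(x_i-x_j).
\end{equation}
Here $c_1,c_2$ are constants and
\[ \Phi=W+\cC,\qquad\cC=\wt W-W+\tfrac12(U-\wt U). \]
Our trial state $\Psi$ is the normalized vector in the bosonic Fock space over $L^2(\Lambda)$ whose $N$-particle component is $\psi/\sqrt{N!}$, up to a common factor. We denote by $\cN$ the number operator and by $\cH=\bigoplus_NH_N$ the Hamiltonian on the torus.

\begin{proposition}\label{prop:N}
For $c$ and $\rho$ small and $L$ large, $z$ can be chosen so that
\[ \langle\Psi,\cN\Psi\rangle=\rho L^3,\qquad\langle\Psi,(\cN-\rho L^3)^2\Psi\rangle\lesssim\rho L^3 . \]
\end{proposition}

\begin{proposition}\label{prop:E}
Let
\[ E_2=4\pi b+\int q\,\omega-3\int q\,\beta,\qquad E_3=\frac16\int\big(\mathbf k^2\wh w^2-2\wh v\,\wh w\big)\,d\mathbf k . \]
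With this choice of $z$,
\[ \limsup_{L\to\infty}L^{-3}\langle\Psi,\cH\Psi\rangle\le\rho^2E_2+\rho^3E_3+C\rho^3 . \]
\end{proposition}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first evaluate the two constants in Proposition \ref{prop:E}.

\begin{lemma}\label{lm:E2}
We have $E_2=4\pi\big(1+\frac{128}{15\sqrt\pi}\eps\big)-48\pi^2\rho\log\xi+O(\rho)$.
\end{lemma}

\begin{proof}
By \eqref{eq:yukawa}, $\int q\omega=4\pi b^2\iint s^2(s+s')^{-1}d\varpi(s)d\varpi(s')$. The integrand is Lipschitz continuous, so removing the infrared cutoff from \eqref{eq:omega} changes this quantity by $O(\rho)$. Without the cutoff, $\wh q=\rho k^2\wh\omega^2$, and the substitution $k=M\sinh t$ gives
\[ \int\rho k^2\wh\omega^3\frac{dk}{(2\pi)^3}=\frac1{16\pi^2\rho^2}\int_0^\infty k\big(\sqrt{k^2+M^2}-k\big)^3dk=\frac{M^5}{80\pi^2\rho^2}=4\pi\,\frac{16}{5\sqrt\pi}\,\eps+O(\rho). \]
Notice that $16/3+16/5=128/15$. By Lemma \ref{lm:two}(i),(ii),
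\[ \int q\beta=\int_{2R_1\le|x|\le\xi}q\,\omega^2+O(\rho)=16\pi^2\rho\log\xi+O(\rho).\qedhere \]
\end{proof}

\begin{lemma}\label{lm:E3}
We have $E_3\le-\big(\frac{112}3\pi^2-64\sqrt3\,\pi\big)\log\xi+C$.
\end{lemma}

\begin{proof}
With $\Pi=\Pi^1\Pi_\ell\in[0,1]$, we have $E_3=-\frac16\int(2\Pi-\Pi^2)\wh v^2\,\mathbf k^{-2}d\mathbf k$. We use the variables $t,\alpha_1,\alpha_2$ from \eqref{eq:v} and put $P=\prod_j\sin\alpha_j$. For rotation invariant integrands,
\[ dk_1dk_2=8\pi^2\prod_{j=1}^3|k_j|\,d|k_j|=512\pi^2\,t^5P^2\,dt\,d\alpha_1d\alpha_2 . \]
Since $\Pi=1$ for $(\ell\min_j\sin\alpha_j)^{-1}\le t\le1/2$, and since $\log\min_j\sin\alpha_j$ is integrable,
\[ E_3\le-\frac{256}3\,J\log\xi+C,\qquad J=\int_{\alpha_j>0,\ \sum\alpha_j=\pi}\frac{P^2}{\sum_j\sin^2\alpha_j}\,d\alpha_1d\alpha_2 . \]
The integrand of $J$ is even and $\pi$-periodic in $\alpha_1$ and in $\alpha_2$. Thus $J$ is $\pi^2/2$ times its mean. With $\mathsf c=\cos\alpha_1$, $\mathsf s=\sin\alpha_1$ and $\phi=\alpha_2-\alpha_3$, the integrand is
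\[ \frac{\mathsf s^2}4\,\frac{(\mathsf c+\cos\phi)^2}{2-\mathsf c^2+\mathsf c\cos\phi}. \]
The mean over $\phi$ of $(2-\mathsf c^2+\mathsf c\cos\phi)^{-1}$ is $\mathsf s^{-1}(4-\mathsf c^2)^{-1/2}$. Polynomial division therefore gives
\begin{align*}
J&=\frac\pi8\int_0^\pi\frac{\mathsf s^2}{\mathsf c^2}\Big(1-3\mathsf s^2+\frac{4\mathsf s^3}{\sqrt{4-\mathsf c^2}}\Big)d\alpha_1\\
&=\frac\pi8\Big[\frac72\alpha_1-\frac32\mathsf s\mathsf c+\frac{(1+2\mathsf c^2)\sqrt{4-\mathsf c^2}-2\mathsf s}{\mathsf c}\Big]_0^\pi=\frac{7\pi^2}{16}-\frac{3\sqrt3\,\pi}4 .
\end{align*}
Here we used that the primitive is continuous at $\alpha_1=\pi/2$.
\end{proof}

Since $\log\xi=-\frac12\log\rho$ and $48\pi^2+\frac{112}3\pi^2-64\sqrt3\pi=64\pi(\frac{4\pi}3-\sqrt3)$, Proposition \ref{prop:E} and the two lemmas give
\begin{equation}\label{eq:gc}
\limsup_{L\to\infty}\frac{\langle\Psi,\cH\Psi\rangle}{L^3}\le4\pi\rho^2\Big[1+\frac{128}{15\sqrt\pi}\rho^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\log\rho+C\rho\Big].
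\end{equation}

It remains to change the ensemble and the boundary conditions; compare \cite[Appendix A]{BCS}. By Proposition \ref{prop:N}, the sectors with $|N-\rho L^3|\le L^2$ carry probability $1-O(1/L)$. As $\cH\ge0$, one of them contains a normalized periodic $\psi_N$ with energy at most $(1+O(1/L))\langle\Psi,\cH\Psi\rangle$. Choose a smooth $\phi$, supported in a cube of side $L'=L+2\sqrt L$, with $\sum_{n\in\mathbb Z^3}\phi^2(x+nL)=1$ and $|\nabla\phi|\lesssim L^{-1/2}$. Then $\psi_N\prod_j\phi(x_j)$ is a normalized Dirichlet state. Its kinetic energy exceeds that of $\psi_N$ by at most $CN/L$. Its potential energy does not exceed that of $\psi_N$, because $V$ is bounded by its periodization.

If $\rho'<\rho$, then $N\ge\rho'L'^3$ for large $L$. Since $E(N,L')$ is non-decreasing in $N$, the right side of \eqref{eq:gc} is an upper bound for $e(\rho')$. Letting $\rho\downarrow\rho'$ proves Theorem \ref{thm:main}.\qed

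\section{A-priori bounds on the trial state}\label{sec:apri}

We write $\bE$ for the expectation of functions of $X$ in the state $\Psi$, so that $\bE F$ is proportional to $\sum_N\frac1{N!}\int_{\Lambda^N}F\psi^2$. We set $\|F\|_{(p)}=(\bE|F|^p)^{1/p}$ and $D_xF(X)=F(X\cup x)-F(X)$. By \eqref{eq:psi}, $\psi^2(X\cup x)=\lambda(x|X)\psi^2(X)$, where
\[ \lambda(x)=\lambda(x|X)=z\,e^{2D_x\wt W-D_x\wt U}\prod_jf_-^2(x-x_j). \]
In other words, $a_x\Psi=\lambda(x)^{1/2}\Psi$. Relabeling the integration variables gives the Georgii-Nguyen-Zessin identity
\begin{equation}\label{eq:GNZ}
\bE\sum_jF(x_j,X\setminus x_j)=\bE\int\lambda(x)F(x,X)\,dx .
\end{equation}
Moreover, $\lambda(y|X\cup x)=\lambda(y|X)\big(1-m_X(x,y)\big)$, with the symmetric kernel $m_X$ defined by
\begin{equation}\label{eq:mX}
1-m_X(x,y)=f_-^2(x-y)\,e^{2D_xD_y\wt W-D_xD_y\wt U}=f^2(x-y)\,e^{2D_xD_y\Phi}.
\end{equation}
The purpose of the cutoffs is that the following bounds hold for every configuration.

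\begin{lemma}\label{lm:det}
For all $X$ we have $|D_x\wt U|+|D_x\wt W|\le C$, and
\[ 0\le D_xD_y\wt U\le2\omega_+(x-y),\qquad|D_xD_y\wt W|\le C\vartheta(x-y). \]
Moreover $m_X=P_X+S_X$, where $P_X$ is a positive semi-definite kernel and $S_X$ is symmetric, with
\[ \sup_x\int|S_X(x,y)|\,dy\le C(\ell^2+\xi^2/\ell). \]
\end{lemma}

\begin{proof}
Since $|\Theta_\tau'|\le4T_\tau$, \eqref{eq:theta} gives $|D_x\wt U|\le C\int_0^\infty\rho(1+\rho\tau)^{-9/8}d\tau\le C$. With $p^x=p_{\tau/2}(y'-x)$, we have
\begin{equation}\label{eq:DDU}
D_xD_y\wt U=\int d\tau\,\theta(\tau)\int dy'\,p^xp^y\int_0^1\!\!\int_0^1\Theta_\tau''\big(\sigma_\tau(y')+t_1p^x+t_2p^y\big)dt_1dt_2 .
\end{equation}
This lies between $0$ and $2\omega_+(x-y)$. Define $P_X$ by setting $t_1=t_2=0$ in the argument of $\Theta_\tau''$. Then $P_X$ is positive semi-definite, because $\Theta''\ge0$. Since $|\Theta_\tau'''|\le C/T_\tau$ and $p_{\tau/2}\le C\tau^{-3/2}$,
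\begin{equation}\label{eq:PX}
\int|D_xD_y\wt U-P_X(x,y)|\,dy\le C\int_{\ell^2}^\infty\frac{\theta(\tau)}{T_\tau\tau^{3/2}}\,d\tau\le C\xi^2/\ell .
\end{equation}

By Lemma \ref{lm:three}, $(|w|+|\nabla w|)(y,x,x')\le C\vartheta(x-y)\vartheta(x'-y)$. Adding points can only increase $\nu(y)$. With $I=\one(\nu(y)\le31)$, the Leibniz rule for differences therefore gives
\begin{equation}\label{eq:G}
|G(y,X)|\le CI,\quad|D_xG(y,X)|\le CI\vartheta(x-y),\quad|D_xD_{x'}G(y,X)|\le CI\vartheta(x-y)\vartheta(x'-y).
\end{equation}
Let $I_i$ be the value of $I$ at $(x_i,X\setminus x_i)$. We claim that $\sum_iI_i\vartheta(x-x_i)\le C$. Indeed, among the points with $I_i=1$, let $x_{i_0}$ be closest to $x$. Then $|x_i-x_{i_0}|\le2|x_i-x|$ for these points, so $\vartheta(x-x_i)\le C\vartheta(x_{i_0}-x_i)$, and the sum is at most $32C$. The bounds on $\wt W$ now follow from
\begin{equation}\label{eq:DW}
\begin{split}
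D_x\wt W&=G(x,X)+\sum_iD_xG(x_i,X\setminus x_i),\\
D_xD_y\wt W&=D_yG(x,X)+D_xG(y,X)+\sum_iD_xD_yG(x_i,X\setminus x_i),
\end{split}
\end{equation}
and from $\vartheta(x-x_i)\vartheta(y-x_i)\le C\vartheta(x-y)\big(\vartheta(x-x_i)+\vartheta(y-x_i)\big)$.

Finally, \eqref{eq:mX} implies $|m_X-D_xD_y\wt U|\le C(1-f_-^2+\omega_+^2+\vartheta)(x-y)$. The integral of the right side is at most $C(\ell^2+\xi)$. Together with \eqref{eq:PX}, this gives the bound on $S_X=m_X-P_X$.
\end{proof}

We can now fix the parameters. By Lemmas \ref{lm:short} and \ref{lm:det}, there is $C_1$, independent of $c$, such that
\[ ze^{-C_1}\Big(1-\sum_j(1-f_-^2)(x-x_j)\Big)\le\lambda(x)\le ze^{C_1}. \]
In particular, $\Psi$ is well defined. Let $C_0=2e^{2C_1}$. We choose $c$ so small that, for small $\rho$,
\begin{equation}\label{eq:c}
\rho\|1-f_-^2\|_1\le\tfrac12,\qquad C_0\rho\sup_{X,x}\int|S_X(x,y)|dy\le\tfrac12,\qquad C_0\rho\|\vartheta\|_1\le1 .
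\end{equation}
By \eqref{eq:GNZ} and translation invariance, the density of $\Psi$ is $\rho(z)=\bE\lambda(0)$. It is continuous in $z$ and satisfies $ze^{-C_1}(1-\rho(z)/2\rho)\le\rho(z)\le ze^{C_1}$. Hence $\rho(z)=\rho$ for some $z\le2e^{C_1}\rho$, which we fix. Then
\begin{equation}\label{eq:bounded}
\bE\lambda(x)=\rho,\qquad0\le\lambda(x)\le C_0\rho,\qquad|m_X(x,y)|+|D_xD_y\Phi|\lesssim\Omega(x-y).
\end{equation}
Iterating \eqref{eq:GNZ}, the $k$-point correlation function $\rho_k$ is at most $(C_0\rho)^k$.

\begin{lemma}\label{lm:poincare}
If $\bE[(N+1)F^2]<\infty$, then
\begin{equation}\label{eq:poincare}
\bE(F-\bE F)^2\le2C_0\rho\;\bE\int|D_xF|^2dx .
\end{equation}
If $\bE F=0$ and $|D_xF|\le h(x)$ for a deterministic $h$, then for $p=2,4,8,\dots$
\begin{equation}\label{eq:moments}
\|F\|_{(p)}\le C_p\big(\rho^{1/2}\|h\|_2+\rho^{1/p}\|h\|_p\big).
\end{equation}
\end{lemma}

\begin{proof}
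For $h=h(x,X)$, let $D^*h=\sum_jh(x_j,X\setminus x_j)-\int\lambda h\,dx$. By \eqref{eq:GNZ},
\begin{equation}\label{eq:adjoint}
\bE[F\,D^*h]=\bE\int\lambda(x)h(x)D_xF\,dx .
\end{equation}
A direct computation gives
\begin{align*}
D_xD^*h=h(x)&+\sum_j(D_xh)(x_j,X\setminus x_j)-\int\lambda(y|X\cup x)D_xh(y)\,dy\\
&+\int\lambda(y)m_X(x,y)h(y)\,dy .
\end{align*}
We insert this in \eqref{eq:adjoint} with $F=D^*h$ and apply \eqref{eq:GNZ} to the sum over $j$. Since $\lambda(x|X)\lambda(y|X\cup x)$ is symmetric in $x,y$, we obtain the Bochner identity
\begin{align*}
\bE(D^*h)^2=\bE\int\lambda h^2&+\bE\iint\lambda(x)\lambda(y|X\cup x)\,D_yh(x)\,D_xh(y)\\
&+\bE\iint\lambda(x)\lambda(y)\,m_X(x,y)h(x)h(y).
\end{align*}
Take $h(x)=D_xF$, with $F$ bounded and supported on finitely many sectors. The second term is then non-negative. By Lemma \ref{lm:det}, \eqref{eq:c} and the Schur test, the third term is at least $-\frac12\bE\int\lambda h^2$. Thus $\cL=D^*D$ satisfies $\bE(\cL F)^2\ge\frac12\bE[F\cL F]$.

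From \eqref{eq:GNZ} and $\lambda\le C_0\rho$, we have $\|(\cL-N)F\|_{(2)}\le C_L\|(N+1)^{1/2}F\|_{(2)}$. By the Kato-Rellich theorem, $\cL$ is essentially self-adjoint on the functions just considered, and its form domain is that of $N$. Its spectrum is therefore contained in $\{0\}\cup[\frac12,\infty)$. Its kernel consists of constants, since $DF=0$ implies $F(X)=F(\emptyset)$ almost surely. This proves \eqref{eq:poincare}.

Applied to $F^{p/2}$, \eqref{eq:poincare} gives
\[ \bE F^p\le(\bE F^{p/2})^2+C_p\rho\big(\|h\|_2^2\,\bE F^{p-2}+\|h\|_p^p\big). \]
We obtain \eqref{eq:moments} by induction, using Young's inequality and interpolation in $L^p(\rho\,dx)$.
\end{proof}

Taking $F=N$ in \eqref{eq:poincare} completes the proof of Proposition \ref{prop:N}. We show next that the cutoffs are negligible.

\begin{lemma}\label{lm:cutoff}
We have $\|D_xD_y\cC\|_{(2)}\lesssim\rho^3\Omega(x-y)$ and $\|D_xD_yD_{y'}\cC\|_{(2)}+\|\nabla_xD_x\cC\|_{(2)}\lesssim\rho^3$.
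\end{lemma}

\begin{proof}
For $\tau\ge\ell^2$ we have $\rho\tau^{3/2}\ge1$, so \eqref{eq:moments} gives $\|\sigma_\tau(y)\|_{(p)}\le C_p\rho^{1/2}\tau^{-3/4}\le C_p\rho^{1/4}T_\tau$. Hence the event $|\sigma_\tau(y)|>T_\tau/2$ has probability smaller than any power of $\rho$, uniformly in $\tau$. Adding up to three points changes $\sigma_\tau(y)$ by less than $T_\tau/2$, and $t^2-\Theta_\tau(t)$ vanishes for $|t|\le T_\tau$. We apply Minkowski's inequality to the analog of \eqref{eq:DDU} for $U-\wt U$, for the configurations $X$ and $X\cup y'$, and to the corresponding formula for $\nabla_xD_x(U-\wt U)$. Since $\omega_+\lesssim\Omega$ and $\int\theta\,d\tau\lesssim\rho^{-2}$, the claimed bounds hold for $U-\wt U$.

To treat $\wt W-W$, we use $\rho_k\le(C_0\rho)^k$ and $e^{t\vartheta}-1\le t\vartheta+e^t\vartheta^2$. For $0\le t\le\log\xi$, we obtain from \eqref{eq:c} and $\|\vartheta\|_2^2\lesssim\xi$ that
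\[ \bE e^{t\nu(y)}\le\exp\Big(C_0\rho\int(e^{t\vartheta}-1)\Big)\lesssim e^t . \]
Thus $\nu(y)$ has bounded moments, and $\bP(\nu(y)>27)\lesssim\xi^{-26}=\rho^{13}$.

Now $\wt W-W$ has the same form as $\wt W$, with $\Xi$ replaced by $\Xi-1$. The corresponding function $G^c$ satisfies \eqref{eq:G}, also after adding one point to $X$, with $I$ replaced by $I^c(y)=(1+\nu(y))^2\one(\nu(y)>27)$. Likewise $|\nabla_yG^c|\lesssim I^c(y)$ and $|\nabla_xD_xG^c|\lesssim I^c(y)\vartheta(x-y)$. By \eqref{eq:DW}, it suffices to bound $I^c(x)$ and $\sum_i\vartheta(x-x_i)I_i^c$ by $C\rho^3$ in $\|\cdot\|_{(2)}$. The first bound follows from Cauchy-Schwarz. For the second, Cauchy-Schwarz and \eqref{eq:GNZ} give
\[ \bE\Big(\sum_i\vartheta(x-x_i)I^c_i\Big)^2\le C_0\rho\int\vartheta(x-y)\,\bE\big[(1+\nu(x))I^c(y)^2\big]dy\lesssim\rho^{13/2}.\qedhere \]
\end{proof}

Correlations will be expressed through the bounded random variables
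\[ \eta(x)=\lambda(x)/\rho-1,\qquad\zeta(x,y)=e^{2D_xD_y\Phi}-1 . \]
We have $\bE\eta=0$, $m_X=m-f^2\zeta$ and $D_y\eta(x)=-m_X(x,y)(1+\eta(x))$. The last estimate in the next lemma is an approximate Gaussian integration by parts.

\begin{lemma}\label{lm:eta}
We have
\begin{equation}\label{eq:etazeta}
\|\eta(x)\|_{(4)}\lesssim\eps^{1/2},\qquad\|\zeta(x,0)\|_{(2)}\lesssim\eps\jp x^{-1/2}(1+\eps|x|)^{-3/2},\qquad|\bE\zeta|\lesssim\rho .
\end{equation}
Moreover, for $F$ as in \eqref{eq:poincare},
\begin{equation}\label{eq:ibp}
\Big|\bE[\eta(0)F]+\int g(x)\,\bE[\lambda(x)D_xF]\,dx\Big|\lesssim\eps\|F\|_{(2)} .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:moments}, since $|D_y\eta(x)|\lesssim\Omega(x-y)$, $\|\Omega\|_2^2\lesssim\xi$ and $\|\Omega\|_4\lesssim1$. The variable $D_xD_yW=n(w(x,y,\cdot))$ has mean zero, and its norm is at most $C\eps\|w(x,y,\cdot)\|_2$. Lemmas \ref{lm:three} and \ref{lm:cutoff}, together with $\zeta=2D_xD_y\Phi+O((D_xD_y\Phi)^2)$, give the bounds on $\zeta$.

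Next we write $m_X(x,y)(1+\eta(x))=2\omega(x-y)+e(x,y)$, with
\[ e(x,y)=-\beta(x-y)+m(x-y)\eta(x)-f^2(x-y)\zeta(x,y)(1+\eta(x)). \]
By Lemma \ref{lm:two}(ii) and \eqref{eq:etazeta}, $\bE\int e(x,y)^2dy\lesssim1$. The variable $\eta(0)+D^*g$ has mean zero. By the equation for $g$ in Lemma \ref{lm:two}(iv),
\[ D_y\big(\eta(0)+D^*g\big)=-e(0,y)+\rho\int g(x)e(x,y)\,dx . \]
Since $\rho\|g\|_1\le1$, Minkowski's inequality and \eqref{eq:poincare} give $\|\eta(0)+D^*g\|_{(2)}\lesssim\eps$. Now \eqref{eq:ibp} follows from \eqref{eq:adjoint}.
\end{proof}

\begin{lemma}\label{lm:corr}
With $x_{ij}=x_i-x_j$, we have
\[ \rho_2=\rho^2f^2(x_{12})\big(1+\gamma(x_{12})\big),\qquad\rho_3=\rho^3\prod_{i<j}f^2(x_{ij})\Big(1+\sum_{i<j}\gamma(x_{ij})+\gamma_3\Big), \]
where $\gamma$ is even, $\gamma_3$ is symmetric, and
\begin{equation}\label{eq:gamma}
|\gamma|\lesssim\eps,\qquad|\gamma_3-2w|\lesssim\rho+\eps^{3/2}\jp\sr^{-1/2}+\jp\sd^{-4}.
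\end{equation}
Moreover, $h_2=f^2(1+\gamma)-1$ satisfies $\|h_2\|_2+\|f^2\gamma\|_2\lesssim\xi^{1/2}$.
\end{lemma}

\begin{proof}
Write $\eta_i=\eta(x_i)$ and $\zeta_{ij}=\zeta(x_i,x_j)$. By \eqref{eq:GNZ}, the formulas for $\rho_2,\rho_3$ hold with
\begin{align*}
1+\gamma(x_{12})&=\bE\big[(1+\eta_1)(1+\eta_2)(1+\zeta_{12})\big],\\
1+\sum_{i<j}\gamma(x_{ij})+\gamma_3&=\bE\Big[e^{2D_{x_1}D_{x_2}D_{x_3}\Phi}\prod_i(1+\eta_i)\prod_{i<j}(1+\zeta_{ij})\Big].
\end{align*}
All factors are bounded. By Lemma \ref{lm:cutoff}, the exponential can be replaced by $e^{2w}$, with an error $O(\rho^3)$. We expand the products. By \eqref{eq:etazeta}, every term containing a factor $\zeta$ has expectation $O(\rho+\eps^{3/2}\jp\sr^{-1/2})$. Hence $|\gamma|\lesssim\eps$, and
\[ |\gamma_3-2w|\lesssim|\bE\eta_1\eta_2\eta_3|+\rho+\eps^{3/2}\jp\sr^{-1/2}+w^2+\eps|w| . \]
The last two terms are $O(\rho+\jp\sd^{-4})$.

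For the first term we apply \eqref{eq:ibp} at the point $x_1$, with $F=\eta_2\eta_3$. The error is $O(\rho)$, and
\[ D_xF=\eta_3D_x\eta_2+\eta_2D_x\eta_3+D_x\eta_2D_x\eta_3 . \]
Since $\bE[(1+\eta(x))(1+\eta_2)\eta_3]=O(\eps)$, we find
\[ |\bE[\lambda(x)\eta_3D_x\eta_2]|\lesssim\rho\big(\eps\,m(x-x_2)+\eps^{1/2}\|\zeta(x,x_2)\|_{(2)}\big). \]
The right side has $L^2(dx)$-norm $O(\rho\eps^{1/2})$, while $\|g\|_2\lesssim\eps^{-1/2}$. So the first two terms of $D_xF$ contribute $O(\rho)$. The third contributes at most a constant times
\[ \rho\int g(x-x_1)\Omega(x-x_2)\Omega(x-x_3)\,dx\lesssim\rho\,\jp{x_{23}}^{-1/2}\|g\|_{5/2}\|\Omega\|_{5/2}^{3/2}\lesssim\eps^{3/2}\jp\sr^{-1/2}. \]
This proves \eqref{eq:gamma}.

Finally, \eqref{eq:GNZ} gives $\rho\int h_2\phi=\bE[\eta(0)n(\phi)]$ for every $\phi\in L^2$. By \eqref{eq:poincare} and \eqref{eq:etazeta}, this is $O(\eps^{3/2}\|\phi\|_2)$. Hence $\|h_2\|_2\lesssim\xi^{1/2}$, and the same holds for $f^2\gamma=h_2+m$.
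\end{proof}

\section{Computation of the energy}\label{sec:energy}

We first make \eqref{eq:local} precise. On a fixed sector, let $F=\prod_{i<j}f(x_{ij})$, and let $F_{ij}$ be the same product without the factor $f(x_{ij})$. Then
\[ |\nabla_i(Fe^\Phi)|^2=F^2e^{2\Phi}\Big(|\nabla_i\Phi|^2-\sum_{j\ne l}A(x_{ij})\cdot A(x_{il})\Big)+\sum_j\nabla f(x_{ij})\cdot\nabla_i\big(f(x_{ij})F_{ij}^2e^{2\Phi}\big), \]
where $j,l\ne i$. We add the potential energy and apply \eqref{eq:weak} in the variable $x_i$, with $\phi=F_{ij}^2e^{2\Phi}$. With \eqref{eq:GNZ} and Lemma \ref{lm:corr}, we obtain
\[ L^{-3}\langle\Psi,\cH\Psi\rangle=\mathrm I+\mathrm{II}+\mathrm{III}, \]
where
\begin{align*}
\mathrm I&=\rho^2\int(1+\gamma)fQ-\rho^3\iint B(x)\cdot B(y)f^2(x-y)\big(1+2\gamma(x)+\gamma(x-y)\big),\\
\mathrm{II}&=-\rho^3\iint B(x)\cdot B(y)f^2(x-y)\,\gamma_3(0,x,y),\\
\mathrm{III}&=\bE\big[\lambda(0)\,|\nabla_xD_x\Phi|^2\big|_{x=0}\big].
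\end{align*}
Proposition \ref{prop:E} is the sum of the following three estimates.

\begin{proposition}\label{prop:I}
We have $\mathrm I=\rho^2E_2+O(\rho^3)$.
\end{proposition}

\begin{proposition}\label{prop:II}
We have $\mathrm{II}=-\frac13\rho^3\int\wh v\,\wh w\,d\mathbf k+O(\rho^3)$.
\end{proposition}

\begin{proposition}\label{prop:III}
We have $\mathrm{III}\le\frac16\rho^3\int\mathbf k^2\wh w^2\,d\mathbf k+C\rho^3$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:I}}

On the support of $Q_2$ we have $(1+\gamma)f=1+O(\eps)$. By Lemma \ref{lm:two}(iii), we can therefore replace $Q$ by $q$, with an error $O(\rho^3)$. Let $\Gamma(x)=\int B(y)\cdot B(y-x)dy$, so that $\wh\Gamma=\frac14k^2\wh m^2$. Since $B$ is odd,
\begin{equation}\label{eq:I}
\mathrm I=\rho^2\int fq+\rho^3\int\Gamma m+\rho^2\int\gamma\,(fq-\rho f^2\Gamma)+2\rho^3\int\gamma\,B\cdot(m*B)+O(\rho^3).
\end{equation}
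By Young's inequality,
\begin{equation}\label{eq:young}
\int|\gamma||B|\,(m*|B|)\lesssim\eps\|B\|_{4/3}^2\|m\|_2\lesssim1 ,
\end{equation}
so the fourth term is $O(\rho^3)$.

In the third term we use the cancellation built into $\omega$. From $m=2\omega-\beta$ and \eqref{eq:riccati},
\[ \rho\Gamma-q+Y=\rho\,(q*\beta-4\pi b\beta)-\frac\rho4\sum_{j=1}^3\partial_j\beta*\partial_j\beta . \]
The $L^1$-norm of the right side is at most $C\rho(\xi+\log^2\xi)\lesssim\eps$. Also $\int q(1-f)\lesssim\eps$. Hence
\[ \Big|\int\gamma\,(fq-\rho f^2\Gamma)\Big|\lesssim\eps^2+\|Y\|_2\|f^2\gamma\|_2\lesssim\rho+\rho^{3/2}\xi^{1/2}\lesssim\rho . \]

The first two terms of \eqref{eq:I} are explicit. By Lemma \ref{lm:two}(i),(ii), $\int fq=4\pi b-\int q\omega+O(\rho)$. Furthermore,
\[ \int\Gamma m=\int k^2\Big(2\wh\omega^3-3\wh\omega^2\wh\beta+\frac32\wh\omega\wh\beta^2-\frac14\wh\beta^3\Big)\frac{dk}{(2\pi)^3}. \]
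The last two contributions are bounded, respectively, by $C\|\beta\|_2^2$ (since $k^2\wh\omega\le4\pi b$) and by $C\|\beta\|_2\|\nabla\beta\|_{4/3}^2$. Both are $O(1)$. With \eqref{eq:riccati} and $\int Y|x|^{-1}\lesssim\rho$, we find
\[ \rho\int\Gamma m=\int(q-Y)(2\omega-3\beta)+O(\rho)=\int q\,(2\omega-3\beta)+O(\rho). \]
Inserting this in \eqref{eq:I} proves the proposition.\qed

\subsection{Proof of Proposition \ref{prop:II}}

We set $A_>=\chi_{2\xi}A$, $B_>=\chi_{2\xi}B$, $B_<=B-B_>$, $\wt A=A+A_>$ and $\wt B=B+B_>$. All these functions are odd. By symmetry in $x,y$, we have $-\mathrm{II}=\rho^3(\mathrm{II}_1+\mathrm{II}_2+\mathrm{II}_3)$, with
\begin{align*}
\mathrm{II}_1&=\iint B_<(x)\cdot\wt B(y)f^2(x-y)\,2w(0,x,y),\\
\mathrm{II}_2&=\iint B_<(x)\cdot\wt B(y)f^2(x-y)\,(\gamma_3-2w)(0,x,y),\\
\mathrm{II}_3&=\iint B_>(x)\cdot B_>(y)f^2(x-y)\,\gamma_3(0,x,y).
\end{align*}

In $\mathrm{II}_1$ we use $|w(0,x,y)|\lesssim\jp x^{-1}\jp y^{-1}$. Replacing $f^2(x-y)$ by $1$ then costs at most $C\|\jp\cdot^{-1}B\|_{8/7}^2\|m\|_4\lesssim1$. By Lemma \ref{lm:two}, the function $|B_<-A_0|+|\wt B-A_0|$ has a bounded integral over $|x|\le2R_1$, and is $O(|x|^{-3}+\eps|x|^{-1})$ elsewhere. By Lemma \ref{lm:three},
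\[ \int(|B|+|A_0|)(y)\,|w(0,x,y)|\,dy\lesssim\jp x^{-1}(1+\eps|x|)^{-2}. \]
So $B_<$ and $\wt B$ can be replaced by $A_0$ with a bounded error. Since $w$ is symmetric,
\[ \mathrm{II}_1=2\iint A_0(x)\cdot A_0(y)\,w(0,x,y)+O(1)=\frac13\int\wh v\,\wh w\,d\mathbf k+O(1). \]

In $\mathrm{II}_2$ we have $\sr\le|x|\le4\xi$. Thus \eqref{eq:gamma} gives $|\gamma_3-2w|\lesssim\eps^{3/2}\jp\sr^{-1/2}+\jp x^{-4}$. Consider first the region $|y-x/2|\ge2|x|+4R_1$, where $\sr=|x|$. The substitution $(x,y)\mapsto(-x,y-x)$ exchanges the first two points of the triple. It preserves this region, the function $\gamma_3-2w$ and the product $f^2(x)f^2(y)f^2(x-y)$. Since $A$ is odd, we may replace $\wt B(y)=f^2(y)\wt A(y)$ by $\frac12f^2(y)(\wt A(y)-\wt A(y-x))$. By Lemma \ref{lm:two}(i),(ii),
\[ |\wt A(y)-\wt A(y-x)|\lesssim\jp x\,|y|^{-3}(1+\eps|y|)^{-1}, \]
and the integral of the right side over $y$ is $O(\jp x(1+\log_+(\xi/\jp x)))$. In the complementary region $|y|\lesssim\jp x$, we use $\int|B(y)|dy\lesssim\jp x$ and $\int|B(y)|\jp\sr^{-1/2}dy\lesssim\jp x^{1/2}$. Altogether,
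\[ |\mathrm{II}_2|\lesssim\int_{|x|\le4\xi}|B(x)|\Big[\eps^{3/2}\jp x^{1/2}\Big(1+\log_+\frac\xi{\jp x}\Big)+\jp x^{-3}\Big]dx\lesssim1 . \]

For $\mathrm{II}_3$ the pointwise bound on $\gamma_3$ is not sufficient. We consider instead
\[ F=\sum_{j\ne l}A_>(x_j)\cdot A_>(x_l)=|n(A_>)|^2-n(|A_>|^2). \]
By \eqref{eq:GNZ},
\[ \iint\rho_3(0,x,y)A_>(x)\cdot A_>(y)=\bE[\lambda(0)F]=\rho\,\bE[\eta(0)F]+\rho^3\int A_>\cdot(h_2*A_>). \]
We insert the formula for $\rho_3$ on the left side and use $A_>-B_>=mA_>$. This gives
\[ \mathrm{II}_3=\rho^{-2}\bE[\eta(0)F]+\int mA_>\cdot\big(h_2*(A_>+B_>)\big)+2\int\gamma\,B_>\cdot(m*B_>). \]
Since $|A_>|\lesssim\xi|x|^{-3}\one_{|x|\ge2\xi}$, we have $\|A_>\|_2^2\lesssim\eps$ and $\|A_>\|_4^4\lesssim\eps^5$. The second term is therefore at most $C\|m\|_2\|h_2\|_2\|A_>\|_2^2\lesssim1$, and the third is bounded by \eqref{eq:young}.

From \eqref{eq:moments} we obtain $\|n(A_>)\|_{(4)}\lesssim\eps^{3/2}$ and $\|F\|_{(2)}\lesssim\eps^3$. Moreover, $D_xF=2A_>(x)\cdot n(A_>)$ and
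\[ |\bE[\lambda(x)n(A_>)]|=\rho\,|\bE[\eta(x)n(A_>)]|\lesssim\rho^2 . \]
Thus \eqref{eq:ibp} gives $|\bE[\eta(0)F]|\lesssim\rho^2\|g\|_2\|A_>\|_2+\eps^4\lesssim\rho^2$. Hence $\mathrm{II}_3=O(1)$.\qed

\subsection{Proof of Proposition \ref{prop:III}}

Let $K_R(x,y)=(\nabla_1w_R)(0,x,y)$ and $K=\sum_RK_R$. Let $Z_R=\sum_{j<l}K_R(x_j,x_l)$ and $Z=\sum_RZ_R$, so that $Z=\nabla_xD_xW|_{x=0}$. The kernels $K_R$ are symmetric, and $\int K_R(x,y)dy=0$. With
\[ \mathfrak l_R(x)=\big(1+\log_+(R/\jp x)\big)(1+|x|/R)^{-4}, \]
Lemma \ref{lm:three} implies, for $p=1,2,4$,
\begin{equation}\label{eq:K}
\|K_R(x,\cdot)\|_p\lesssim R^{-3+3/p}\,\mathfrak l_R(x),\qquad\int|K_R(x,y)|\big(\Omega(y)+\Omega(x-y)\big)dy\lesssim R^{-1}\mathfrak l_R(x).
\end{equation}
We write $\bE_0F=\bE[(1+\eta(0))F]$, so that $\bE_0\le C_0\bE$ on non-negative functions. This expectation satisfies \eqref{eq:GNZ} with $\lambda$ replaced by $\lambda_0(x)=\lambda(x|X\cup0)$, and $|\lambda_0(x)-\rho|\lesssim\rho(|\eta(x)|+\Omega(x))$.

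We have $D_xZ_R=n(K_R(x,\cdot))$, $\int D_xZ_R\,dx=0$ and $2Z_R=\sum_j(D_{x_j}Z_R)(X\setminus x_j)$. Therefore
\begin{equation}\label{eq:Zibp}
2\,\bE_0[Z_R\cdot F]=\bE_0\int\lambda_0\,D_xZ_R\cdot D_xF\,dx+\bE_0[\cR_R\cdot F],\qquad\cR_R=\int(\lambda_0(x)-\rho)D_xZ_R\,dx .
\end{equation}
By H\"older's inequality, \eqref{eq:moments}, \eqref{eq:etazeta} and \eqref{eq:K},
\[ \|\cR_R\|_{(2)}\lesssim\rho\int\Big[\eps^{1/2}\big(\eps R^{-3/2}+\eps^{1/2}R^{-9/4}\big)+\Omega(x)\,\eps R^{-3/2}\Big]\mathfrak l_R(x)\,dx\lesssim\rho\,(\eps R)^{1/2}. \]
For $F=Z_R$, the first term on the right side of \eqref{eq:Zibp} is at most $C\rho^2\|K_R\|_2^2\lesssim\rho^2$. It follows that $\bE_0|Z_R|^2\lesssim\rho^2$. In particular $\bE_0|Z|^2\lesssim\rho^2\log^2\xi$, and Lemma \ref{lm:cutoff} gives $\mathrm{III}=\rho\,\bE_0|Z|^2+O(\rho^3)$.

Now we take $F=Z_R+2\sum_{R'>R}Z_{R'}$ in \eqref{eq:Zibp} and sum over $R$. Since $\sum_R(\eps R)^{1/2}(1+\log(\ell/R))\lesssim1$, we obtain
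\[ 2\,\mathrm{III}=\int\bE\big[\lambda(0)\lambda_0(x)\,|n(K(x,\cdot))|^2\big]dx+O(\rho^3). \]
We apply \eqref{eq:GNZ} to one of the two factors $n(K(x,\cdot))$. The integral becomes
\begin{equation}\label{eq:last}
\iint\rho_3(0,x,y)|K(x,y)|^2+\iint\bE\Big[\lambda(0)\lambda_0(x)\big(\lambda(y|X\cup\{0,x\})-\rho\big)\,K(x,y)\cdot n(K(x,\cdot))\Big],
\end{equation}
where we used $\int K(x,y)dy=0$ to subtract $\rho$. We have
\[ \big\|\lambda(y|X\cup\{0,x\})-\rho\big\|_{(2)}\lesssim\rho\big(\eps^{1/2}+\Omega(y)+\Omega(x-y)\big). \]
Also $\eps^{1/2}\lesssim R^{-1/2}$, and $\sum_RR^{-\alpha}\mathfrak l_R(x)\lesssim\jp x^{-\alpha}(1+\eps|x|)^{-2}$ for $\alpha=\frac12,\frac32$. By \eqref{eq:K}, the second term in \eqref{eq:last} is thus bounded by a constant times
\[ \rho^3\int\Big(\sum_RR^{-1/2}\mathfrak l_R\Big)\Big(\eps\sum_RR^{-3/2}\mathfrak l_R\Big)dx\lesssim\rho^3\eps\int\frac{dx}{\jp x^2(1+\eps|x|)^4}\lesssim\rho^3 . \]
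In the first term we use $\rho_3\le\rho^3(1+C\eps+C\jp\sd^{-2})$, which follows from Lemma \ref{lm:corr}. Since $\|K\|_2\lesssim\log\xi$ and $\|\jp\sd^{-1}K_R\|_2\lesssim R^{-1}$, this term is at most $\rho^3\|K\|_2^2+C\rho^3$. Finally, $\|K\|_2^2=\frac13\int\mathbf k^2\wh w^2d\mathbf k$ by symmetry.\qed

\appendix
\section{Proof of Lemmas \ref{lm:two}, \ref{lm:three} and \ref{lm:short}}\label{app}

\begin{proof}[Proof of Lemmas \ref{lm:two} and \ref{lm:short}]
We first collect properties of $f_0$; see also \cite{BBCOS2,RT}. By strict convexity and truncation, the minimizer of \eqref{eq:a} is unique and even, with $0\le f_0\le1$. The variations $f_0(1+t\phi)$ give
\begin{equation}\label{eq:EL}
\int\nabla f_0\cdot\nabla(f_0\phi)+\tfrac12Vf_0^2\phi=0
\end{equation}
for compactly supported $\phi\in H^1\cap L^\infty$. The variations $(f_0-t\phi)_+$, with $t,\phi\ge0$, show that $\mu=\Delta f_0/4\pi$ is a non-negative measure. For $|x|>R_0$ it has density $Vf_0/8\pi$. Hence $\mu$ is finite and $1-f_0=|x|^{-1}*\mu$. Letting $\phi\uparrow1$ in \eqref{eq:EL} shows that its mass is $\fa=1$. In particular $1-f_0\gtrsim\jp x^{-1}$, and
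\[ f_1(x)=\int\big(|x|^{-1}-|x-y|^{-1}\big)d\mu(y). \]
For $|y|\le|x|/2$ we expand to second order in $y$; the linear term vanishes because $\mu$ is even. For $|y|>|x|/2$ we use \eqref{eq:V}. We find, for $|x|\ge2R_0$,
\begin{equation}\label{eq:f1}
|f_1|+|x||\nabla f_1|+|x|^2|\Delta f_1|\lesssim|x|^{-2-\delta}.
\end{equation}
This also shows the existence of $R_1$.

From the definition of $\varpi$, we have $\int s^je^{-sr}d\varpi\lesssim\eps^j(1+\eps r)^{-j-1}$ for $j\le2$, as well as
\[ \int s\,d\varpi=\frac{4M}{3\pi}+O(\rho)=b-1+O(\rho),\qquad\int s^2d\varpi=4\pi b\rho+\rho^2 . \]
Part (i) follows from \eqref{eq:yukawa}. Writing $u=1-b+b\int|x|^{-1}(1-e^{-s|x|})d\varpi$, we also obtain
\begin{equation}\label{eq:u}
|u|\lesssim\min(\eps,\rho\jp x),\qquad|\nabla u|\lesssim\rho,\qquad\Delta u=-q .
\end{equation}
Thus $f\ge0$ and $f=f_0+O(\eps)$.

We show next that $1-f\ge\omega_+$, which implies $f\le f_-\le1$. For $|x|\ge2\xi$ this is clear, since $1-f=\omega$. For $|x|\le\log\xi$ we have $1-f\gtrsim1/\log\xi$, while $\omega_+\lesssim\eps$. In the remaining region, $1-f=\omega+O(|x|^{-2})$ and $\omega-\omega_+\ge\int_0^{\ell^2}\theta p_\tau d\tau\gtrsim|x|^{-1}$. This proves the claim for small $\rho$.

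The pointwise bounds in (ii) follow from (i), \eqref{eq:f1} and the formula for $f$ after \eqref{eq:f}. The bounds on the norms follow by integration, using $\nabla\beta=2(\nabla\omega+B)$ and $\|\nabla f_0\|_2^2\le4\pi$. Moreover,
\[ 1-f_-\le1-f(1+\omega_+)=(\omega-\omega_+)+(1-f-\omega)+(1-f)\omega_+ . \]
By \eqref{eq:theta}, the first term has integral at most $C\ell^2$. The other two have $L^1$-norm at most $C\xi$. This proves Lemma \ref{lm:short}.

For (iii), let $\tilde u=f-bf_0$, which vanishes for $|x|\le R_1$. By \eqref{eq:EL} with test function $f\phi/f_0$, \eqref{eq:weak} holds with $Q=\frac12V\tilde u-\Delta\tilde u$. Hence $Q=q+Q_1+Q_2$, where
\[ Q_1=\tfrac12V\tilde u+\Delta\big((1-\chi_{R_1})u\big),\qquad Q_2=b\,\Delta(\chi_\xi f_1). \]
Since $|\tilde u|\lesssim\rho\jp x$, the stated properties follow from \eqref{eq:V}, \eqref{eq:f1} and \eqref{eq:u}.

For (iv), we write $p^2=k^2+\rho^2$ and observe that
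\[ \rho\,\wh g(k)=1-\frac p{\sqrt{p^2+M^2}}=\frac2\pi\int_0^M\frac{t^2}{p^2+t^2}\,\frac{dt}{\sqrt{M^2-t^2}} . \]
So $g$ is a positive combination of Yukawa potentials, and $\rho\int g\le1$. The convolution identity is the definition of $g$, and it implies $g\le2\omega$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:three}]
We decompose $\wh w_R$ further, using $\Pi^1=\sum_{r=1,2,4,\dots}(\Pi^r-\Pi^{2r})$. On the support of the piece with indices $r,R$, we have $\max_j|k_j|\simeq1/r$ and $\min_j|k_j|\simeq1/R$, and only $r\le2R$ contributes. By a smooth partition of unity, homogeneous of degree zero, we may assume that $|k_3|\le2\min(|k_1|,|k_2|)$, up to a permutation. Then $|k_1|\simeq|k_2|\simeq1/r$ and $|k_3|\simeq1/R$.

We use $k_1,k_3$ as independent variables. By the last formula in \eqref{eq:v}, the derivative $\partial_{k_1}^\alpha\partial_{k_3}^{\alpha'}$ of this piece is bounded by $C_{\alpha,\alpha'}r^{4+|\alpha|}R^{|\alpha'|}$. Its support has volume at most $C(rR)^{-3}$. Integrating by parts, its inverse Fourier transform is bounded by
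\[ C_n\,rR^{-3}\,(1+|x_1-x_2|/r)^{-n}(1+|x_3-x_2|/R)^{-n}. \]
The gradient obeys the same bound without the factor $r$. Summing over $r$ gives the estimate on $\nabla w_R$, and also $|w_R|+|\nabla w_R|\le C_nR^{-2}(1+\sd/R)^{-n}$. Summing over $R\le\ell$ gives the estimate on $w$ and $\nabla w$.
\end{proof}

\end{document}
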